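\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ep}{\epsilon}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\all}{\mathrm{all}}
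\newcommand{\up}[1]{^{(#1)}}
\newcommand{\sm}[4]{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\df}{def}

\title[Non-Gorenstein $R=\bT$ at squarefree level]{Non-Gorenstein $R=\bT$ at squarefree level: Ranks and Gorenstein defects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hsu, Wake, and Wang-Erickson found a splitting criterion for an Eisenstein pseudodeformation ring $R$ of level $\ell_0\ell_1$ to have its minimal rank $3$, and proved $R=\bT$ in that case. We extend the criterion to every rank, show that one of its two conditions always holds, and determine the ring $\bT/p\bT$. For $p\geq5$, we also prove their conjecture that $R=\bT$ at every squarefree level, and we compute the Gorenstein defect of $\bT$.
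\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}
Fix a prime $p\geq5$, a squarefree integer $N$, and signs $\ep=(\ep_\ell)_{\ell\mid N}$, not all equal to $+1$. There is one normalized Eisenstein series of weight $2$ and level $\Gamma_0(N)$ on which each Atkin--Lehner involution $W_\ell$ acts by $\ep_\ell$. Together with $p$, it determines a maximal ideal of the algebra generated by the $T_q$ for $q\nmid N$ and the $W_\ell$. Write $\bT$ for the completion at this ideal and $\bT^0$ for its cuspidal quotient. Wake and Wang-Erickson \cite{WWE} constructed a pseudodeformation ring $R$ and a surjection $R\to\bT$. They proved that it is an isomorphism in several cases, in all of which the rings are complete intersections.

Hsu, Wake, and Wang-Erickson \cite{part1,part2} went beyond complete intersections in the following setting.

\begin{assump}\label{assump}
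We have $N=\ell_0\ell_1$ and $\ep=(-1,-1)$, where
\begin{enumerate}
\item $\ell_0\equiv1\pmod p$;
\item $\ell_1\not\equiv0,\pm1\pmod p$, and $\ell_1$ is a $p$th power modulo $\ell_0$;
\item the corresponding algebra $\bT_{\ell_0}$ of level $\ell_0$ has $\Z_p$-rank $2$.
\end{enumerate}
\end{assump}

Here $\rk\bT\geq3$ by a theorem of Ribet (see \cite{yoo19}). The main theorem of \cite{part2} involves two degree $p$ extensions $K'$ and $K''$ of $K=\Q(\zeta_p,\ell_1^{1/p})$. It says that $\dim_{\F_p}R/pR>3$ exactly when
\begin{enumerate}[label=(\roman*)]
\item $K'/K$ is split at every prime over $\ell_1$, and
\item $K'K''/K$ is totally split at some prime over $\ell_0$.
\end{enumerate}
When one of these fails, it follows that $R=\bT$. When both hold, the theorem determines neither the size of $R$ nor whether $R=\bT$. Condition (i) held in every example computed in \cite[\S5]{part2}, and this was left unexplained. The present paper settles these three points.

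\subsection{Main results}
The criterion for higher ranks is stated in terms of a tower of fields. Put $\Lambda_k=\F_p[y]/(y^k)$, let $\omega$ be the mod-$p$ cyclotomic character, and let $b\up1$ be a Kummer cocycle of $\ell_1$.

\begin{defn}\label{defn: admissible}
Under Assumption \ref{assump}, a representation $\rho_k:G_{\Q,Np}\to\GL_2(\Lambda_k)$ is \emph{admissible} if
\begin{enumerate}[label=(\alph*)]
\item it has determinant $\omega$, is finite-flat at $p$, and is isomorphic to $\sm{\omega}{b\up1}01$ modulo $y$;
\item the decomposition and inertia groups at $\ell_0$ generate the same $\Lambda_k$-subalgebra of $M_2(\Lambda_k)$;
\item when $k\geq2$, it cannot be made upper-triangular modulo $y^2$.
\end{enumerate}
Choose a vector in $\Lambda_k^2$ whose reduction is not in the Galois-stable line, and let $K_k$ be its field of definition over $\Q(\zeta_p)$.
\end{defn}

\begin{thm}\label{thm: ranks}
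Under Assumption \ref{assump}, let $d$ be the number of newforms of level $N$ that contribute to $\bT\otimes\overline\Q_p$, so that $\rk\bT=d+2$.
\begin{enumerate}
\item Condition \textup{(i)} always holds.
\item We have $R/pR\cong\bT/p\bT\cong\F_p[g,y]/(g^2,gy,y^{d+1})$. In particular, $\bT$ is never Gorenstein.
\item An admissible $\rho_k$ exists for all $k\leq d+1$. Whenever one exists, it is unique up to conjugation and automorphisms of $\Lambda_k$, the field $K_k$ is unique up to isomorphism, and $[K_k:\Q(\zeta_p)]=p^{2k-1}$.
\item For every $k\geq1$,
\[
\dim_{\F_p}R/pR\geq k+2\iff K_k\text{ exists and embeds in }\Q_{\ell_0}.
\]
\end{enumerate}
\end{thm}

Thus the first field in the tower that does not embed in $\Q_{\ell_0}$ is $K_{d+1}$. We have $K_1=K$ and $K_2\cong K'K''$, so the case $k=1$ of (4) is Ribet's bound and the case $k=2$ is the criterion of \cite{part2}.

Hypothesis (3) of Assumption \ref{assump} is equivalent to the non-vanishing of Merel's number \cite{merel}. When it fails, uniqueness of the newform can be read off at level $\ell_0$.

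\begin{thm}\label{thm: non-Merel}
Keep parts \textup{(1)} and \textup{(2)} of Assumption \ref{assump}, but suppose that $\rk\bT_{\ell_0}>2$. Let $\mathfrak I$ be the Eisenstein ideal of $\bT_{\ell_0}$. Then exactly one newform of level $N$ contributes to $\bT$ if and only if
\[
T_{\ell_1}-\ell_1-1\notin p\bT_{\ell_0}+\mathfrak I^3.
\]
\end{thm}

Both results rest on the next theorem, which is the conjecture of \cite[\S1.3]{part1} for $p\geq5$. From here on, $N$ and $\ep$ are arbitrary.

\begin{thm}\label{thm: R=T}
The map $R\to\bT$ is an isomorphism.
\end{thm}

The \emph{Gorenstein defect} $\df(\bT)$ is one less than the minimal number of generators of the $\bT$-module $\bT^\vee=\Hom_{\Z_p}(\bT,\Z_p)$. Put
\[
\cL=\{\ell\mid N:\ep_\ell=-1\},\qquad n=\#\{\ell\mid N:\ell\equiv-\ep_\ell\bmod p\}.
\]
If $\#\cL=2$, let $n'$ be the number of orderings $(\ell,\ell')$ of $\cL$ such that $\ell\equiv1\pmod p$ and $\ell'$ is not a $p$th power modulo $\ell$. If $\#\cL\geq3$, let $n'=0$.

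\begin{thm}\label{thm: defect}
If $\#\cL\geq2$, then $\df(\bT)=n-n'$. If in addition $\bT^0\neq0$, then $\df(\bT^0)=n-1$.
\end{thm}

When $\#\cL=1$, the ring $\bT$ is a complete intersection \cite[Thm.\ 1.4.1]{WWE}, so $\df(\bT)$ is now known in every case. Disregard the case $\bT=\Z_p$, and the primes with $\ep_\ell=1$ and $\ell\not\equiv-1\pmod p$, which do not affect $R$. Then $\bT$ is Gorenstein only in the situations treated in \cite[\S1.4]{WWE}. This confirms the expectations stated in \cite[\S\S1.1, 1.3]{part1}.

We do not treat $p\leq3$, and we do not give a closed formula like Merel's for condition (ii).

\subsection{The method, and earlier work}
The ring $R$ is the weight zero part of a graded ring $A$ that parameterizes matrix-valued representations. We present $A$ by five Pfaffians for each prime dividing $N$. This gives a self-dual differential graded algebra $\cP$ with $H_0(\cP)=A$. It is one step too long for a depth argument to show directly that $R$ is $\Z_p$-flat. The excess comes from the reciprocity law for the Brauer group, which supplies a relation among the equations, that is, a cycle $\sigma\in\cP$. We prove that multiplication by $\sigma$ embeds $R$ in a torsion-free part of $H_1(\cP)$. Dualizing this embedding computes $\bT^\vee$. The same reciprocity law explains condition (i).

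Unlike \cite{part1,part2}, we use modularity lifting theorems. Results of Skinner--Wiles \cite{SW}, Pan \cite{pan}, and Newton--Thorne \cite{NT} show that the kernel of $R\to\bT$ is finite, and our task is to show that it vanishes. For irreducible residual representations, deducing flatness from finiteness and the Cohen--Macaulay property of local deformation rings is a known strategy; see \cite[\S5]{snowden}. Local rings of the kind that occur here were studied in \cite{shotton,BKM}. Our depth estimate is a simple instance of Stanley's work on torus covariants \cite{stanley}. We also borrow a standard device from the theory of matrix factorizations \cite{eisenbud}: partial derivatives of the potential act null-homotopically.

Among recent results, Lang, M\"uller, and Palvannan \cite{LMP} prove integral Eisenstein $R=\bT$ theorems at prime and prime-square level, and Hsu, Pozzi, and Wang-Erickson \cite{HPWE} formulate a wider conjecture at squarefree level. The defect of $\bT^0$ is tied to the dimension of the Eisenstein kernel of $J_0(N)$, on which there are earlier results of Ribet and Yoo; see \cite{yoo16,yoo17}.

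\subsection{Organization of the paper}
Section \ref{sec: presentation} gives the presentation of $A$. Theorems \ref{thm: R=T} and \ref{thm: defect} are proved for $p\nmid N$ in Sections \ref{sec: R=T} and \ref{sec: defect}, and for $p\mid N$ in Section \ref{sec: p divides N}. Section \ref{sec: ranks} specializes to level $\ell_0\ell_1$ and proves Theorems \ref{thm: ranks} and \ref{thm: non-Merel}.

\section{Generators, relations, and a relation among the relations}\label{sec: presentation}

In this section we write down equations for the deformation problem. Until Section \ref{sec: p divides N} we assume that $p\nmid N$.

\subsection{Notation and conventions}
Let $r$ be the number of primes dividing $N$; the letter $\ell$ always denotes one of them. Let $G=G_{\Q,Np}$, let $\kappa$ be the $p$-adic cyclotomic character, and let $\cc\in G$ be a complex conjugation. Choose decomposition and inertia groups $G_\ell\supset I_\ell$, an arithmetic Frobenius $\Fr_\ell$, and an element $\gamma_\ell$ generating the maximal pro-$p$ quotient of $I_\ell$. Let $\chi_\ell$ be the unramified character with $\chi_\ell(\Fr_\ell)=-\ep_\ell$.

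Following \cite{WWE19,WWE,part1}, $R$ is the scalar ring of the universal Cayley--Hamilton representation $\rho:G\to E^\times$ that deforms the pseudorepresentation of $\bar\rho=\omega\oplus1$, has determinant $\kappa$, is finite-flat at $p$, and satisfies the \emph{unramified-or-Steinberg} condition
\begin{equation}\label{eq: US}
(\rho(g_1)-\chi_\ell\kappa(g_1))(\rho(g_2)-\chi_\ell(g_2))=0\quad\text{on }(I_\ell\times G_\ell)\cup(G_\ell\times I_\ell)
\end{equation}
for each $\ell$. It is topologically generated by traces. Write $\m$ for its maximal ideal and $I$ for the kernel of the map $R\to\Z_p$ given by $\kappa\oplus1$. The ring $\bT$ is reduced and finite flat over $\Z_p$. Ohta \cite[Thm.\ 3.1.3]{ohta} proved that
\begin{equation}\label{eq: Ohta}
\bT^0/I\bT^0\cong\Z_p\Big/\prod_\ell(1+\ep_\ell\ell)\Z_p.
\end{equation}

Given variables $t_1,\dots,t_k$ with \emph{weights} in $\{0,\pm1\}$, let $\Z_p\{t_1,\dots,t_k\}$ be the direct sum of the weight spaces in the power series ring. This is a Noetherian graded ring whose weight zero part is complete local. In such a ring, and in its graded quotients, $\n$ denotes the maximal homogeneous ideal and $\m$ its weight zero part.

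\subsection{Graded deformation rings}
The idempotents $(1\mp\rho(\cc))/2$ make $E$ a generalized matrix algebra $\sm RBCR$ with $BC\subset\m$. Let $A$ be the quotient of $\mathrm{Sym}_R(B\oplus C)$ in which each product of $b\in B$ and $c\in C$ is identified with $bc\in R$. Give $B$ weight $1$ and $C$ weight $-1$. By \cite[Props.\ 1.3.9, 1.3.13]{BC}, we have $A_0=R$, and $A$ carries a universal representation $\rho:G\to\GL_2(A)$ whose $(i,j)$ entry has weight $j-i$. That is, maps from $A$ to a finite local ring that are local on $R$ correspond to representations with residual semisimplification $\bar\rho$ that satisfy the conditions above and send $\cc$ to $\sm{-1}001$. From now on $B$ and $C$ mean $A_1$ and $A_{-1}$.

Define $A^\all$ in the same way, omitting \eqref{eq: US}. The completions of $A$ and $A^\all$ at $\n$ classify those representations that lift $\bar\rho$ itself.

Put $\ad=\ad^0\bar\rho=\F_p(1)\oplus\F_p\oplus\F_p(-1)$. The functor of finite-flat lifts of $\bar\rho|_{G_p}$ with determinant $\kappa$ is formally smooth \cite[\S2.4.1]{CHT}. Its tangent space $L_p\subset H^1(\Q_p,\ad)$ is the sum of the unit classes in $H^1(\Q_p,\F_p(1))$ and the unramified classes in $H^1(\Q_p,\F_p)$. Let $L_\ell\subset H^1(\Q_\ell,\ad)$ be the unramified subspace.

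\begin{lem}\label{lem: cohomology}
The first of the maps
\[
H^1(G,\ad)\to\bigoplus_{v\mid Np}H^1(\Q_v,\ad)/L_v,\qquad H^2(G,\ad)\to\bigoplus_{v\mid Np}H^2(\Q_v,\ad)
\]
is bijective and the second is injective.
\end{lem}

\begin{proof}
By Poitou--Tate duality, it is enough to show that the Selmer group defined by the $L_v$ and its dual Selmer group both vanish. The Selmer conditions for $\F_p(1)$ and $\F_p$ are dual to each other, and their Selmer groups vanish because $\Z^\times\otimes\F_p$ and the class group of $\Q$ are trivial. The Selmer group of $\F_p(-1)$ vanishes by Herbrand's theorem, since $B_2=1/6$. Every local and global term in the Greenberg--Wiles formula for $\F_p(-1)$ is trivial when $p\geq5$, so its dual Selmer group vanishes as well.
\end{proof}

\subsection{The presentation}
Let
\[
S=\Z_p\{x_\ell,b_\ell,c_\ell\}_{\ell\mid N}\ \subset\ \tilde S=\Z_p\{x_\ell,b_\ell,c_\ell,u_\ell,v_\ell,w_\ell\}_{\ell\mid N},
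\]
where $x,u$ have weight $0$, $b,v$ have weight $1$, and $c,w$ have weight $-1$. We drop the subscript $\ell$ when only one prime is involved. Put $\theta=x^2+bc$ and
\[
U=\begin{pmatrix}x&b\\c&-x\end{pmatrix},\quad\Sigma=\sqrt{1+\theta}+U,\quad
\Phi=\begin{pmatrix}\ell+u&v\\w&\frac{\ell+vw}{\ell+u}\end{pmatrix},\quad Z=\Phi\Sigma\Phi^{-1}\Sigma^{-\ell}.
\]
Thus $U^2=\theta$, $\det\Sigma=1$, and $\det\Phi=\ell$.

Sending $\Sigma_\ell$ to $\rho(\gamma_\ell)$ defines a graded map $S\to A^\all$. Tangent vectors of $A^\all/p$ at $\n$ are cocycles that vanish at $\cc$ and lie in $L_p$ at $p$. No non-zero coboundary vanishes at $\cc$, so by Lemma \ref{lem: cohomology} such a cocycle is determined by its values at the $\gamma_\ell$. Hence $S\to A^\all$ is surjective. Fix a graded retraction $\tilde S\to S$ that takes $\Phi_\ell$ to a lift of $\rho(\Fr_\ell)$, and use it to regard $u_\ell,v_\ell,w_\ell$ also as elements of $S$. These elements lie in the ideal generated by the variables of $S$, as one sees from the point $\kappa\oplus1$.

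\begin{prop}\label{prop: presentation}
The kernel $\fa$ of $S\to A^\all$ is generated by the entries of the matrices $Z_\ell-1$. Moreover, there are $\mu_{\ell,ij}\in S_{1+i-j}$, with every $\mu_{\ell,12}$ a unit, such that
\[
\Omega=\sum_{\ell,i,j}\mu_{\ell,ij}(Z_\ell-1)_{ij}\in\tilde S_1
\]
maps to zero in $S$.
\end{prop}

\begin{proof}
The restriction $\rho|_{G_\ell}$ factors through $\Z_p\rtimes\widehat\Z$, which is generated by $\gamma_\ell$ and $\Fr_\ell$ with the relation $\Fr_\ell\gamma_\ell\Fr_\ell^{-1}=\gamma_\ell^\ell$. So the entries of $Z_\ell-1$ lie in $\fa$.

A non-zero functional $\phi:\fa/\n\fa\to\F_p$ defines a quotient $A'$ of $\widehat S$ that is an extension of $\widehat A^\all$ by $\F_p$. Let $o(\phi)\in H^2(G,\ad)$ be the obstruction to lifting $\rho$ to $A'$ with determinant $\kappa$. It vanishes at $p$ by formal smoothness. The presentation of $\Z_p\rtimes\widehat\Z$ identifies $H^2(\Q_\ell,\ad)$ with $\ad/(\Fr_\ell-\ell)\ad$, summand by summand, and identifies $o(\phi)|_\ell$ with the class of $\phi(Z_\ell-1)$.

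Suppose that $\phi(Z_\ell-1)=0$ for all $\ell$. Then $(\Sigma_\ell,\Phi_\ell)$ defines a lift of $\rho|_{G_\ell}$ to $A'$, and $o(\phi)=0$ by Lemma \ref{lem: cohomology}. By the same lemma, there is a global lift $\rho'$ that is finite-flat at $p$ and differs from each of these local lifts by an unramified class. Thus $\rho'(\gamma_\ell)=\Sigma_\ell$. Conjugating by a matrix that is trivial over $\widehat A^\all$ normalizes $\rho'(\cc)$ and does not change $\rho'(\gamma_\ell)$. We obtain an $S$-algebra map $A^\all\to A'$, contradicting $\phi\neq0$. The first claim follows by Nakayama's lemma.

The operator $\Fr_\ell-\ell$ kills $\F_p(1)$. Therefore the $\F_p(1)$-component of $o(\phi)$ has local invariant $\mu_\ell\,\phi((Z_\ell)_{12})$ at $\ell$, for a unit $\mu_\ell$ independent of $\phi$. These invariants sum to zero by reciprocity. As $\phi$ is arbitrary, $\sum_\ell\mu_\ell(Z_\ell)_{12}\in\n\fa$. Expressing this element in terms of the generators of $\fa$ gives the second claim.
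\end{proof}

Write $\Phi+\ep_\ell\ell=\sm svwt$, and let $J_\ell\subset\tilde S$ be generated by $\theta$ and the entries of $(\Phi+\ep_\ell\ell)U$. These generators are
\begin{equation}\label{eq: five}
x^2+bc,\qquad wx+tc,\qquad wb-tx,\qquad sb-vx,\qquad sx+vc.
\end{equation}

\begin{lem}\label{lem: local}
The entries of $Z_\ell-1$ lie in $J_\ell$, and $A=S/\sum_\ell J_\ell S$.
\end{lem}

\begin{proof}
Modulo $J_\ell$ we have $\Sigma=1+U$, $U^2=0$, and $\Phi U=-\ep_\ell\ell U$. Taking adjugates in the last equation gives $U\Phi=-\ep_\ell U$. These identities imply $Z=1$ and \eqref{eq: US}. Conversely, \eqref{eq: US} for $(\gamma_\ell,\gamma_\ell)$ says that $(\tr\Sigma-2)\Sigma=(\Sigma-1)^2=0$, so $\theta=0$. Then \eqref{eq: US} for $(\Fr_\ell,\gamma_\ell)$ gives the other four equations.
\end{proof}

The ideal $I$ is generated by $BC$ and the $x_\ell$. Since $t\equiv1+\ep_\ell\ell\pmod I$, the second and third equations of \eqref{eq: five} give
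\begin{equation}\label{eq: torsion}
(1+\ep_\ell\ell)c_\ell\in IC,\qquad(1+\ep_\ell\ell)x_\ell\in I^2+BC.
\end{equation}
In particular $C/IC$ and $I/I^2$ are finite.

\section{The isomorphism $R=\bT$}\label{sec: R=T}

We first deduce from known results that $R\to\bT$ has finite kernel. The rest of the section shows that $R$ has no $p$-torsion.

\subsection{The generic fiber}
We use the following three theorems.
\begin{itemize}
\item \cite[Thm.\ 5.1.1(1)]{pan} Consider pseudodeformations of $\bar\rho$ on $G$ with determinant $\kappa$ whose restriction to $G_p$ is a sum of characters $\psi+\kappa\psi^{-1}$, with $\psi$ lifting $1$. Their universal ring is finite over $\Z_p[\![1+p\Z_p]\!]$, which acts through $\psi|_{I_p}$.
\item \cite{SW} An irreducible representation $G\to\GL_2(\overline\Q_p)$ with determinant $\kappa$ and residual semisimplification $\bar\rho$, whose restriction to $G_p$ has an unramified quotient of rank one, comes from a newform.
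\item \cite[Thm.\ B]{NT} If $V$ comes from a newform of weight $2$ without complex multiplication, then $H^1_f(\Q,\ad\,V)=0$. As recalled in \cite[\S1]{NT}, the local conditions $H^1_f$ and $H^1_g$ agree here. So a self-extension of $V$ that is de Rham at $p$ is split.
\end{itemize}

\begin{prop}\label{prop: generic}
The ring $R$ is finite over $\Z_p$, and $R[1/p]\cong\bT[1/p]$.
\end{prop}

\begin{proof}
By the connected-\'etale sequence, $\rho|_{G_p}$ over $\widehat A$ is an extension of an unramified character $\psi$ by $\kappa\psi^{-1}$. On elements where $\omega\neq1$, the character $\psi$ takes values in $R$ by Hensel's lemma, and these elements generate $G_p$. So Pan's theorem shows that $R$ is finite over $\Z_p$. It remains to show that every point $\xi:R\to\overline\Q_p$ factors through $\bT$ and has zero tangent space.

If $\xi(BC)=0$, then $\xi(x_\ell)^2=0$ for all $\ell$, so $\xi(I)=0$. This is the Eisenstein point, and its tangent space is zero because $I/I^2$ is finite.

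Otherwise, choose $b\in B$ and $c\in C$ with $\xi(bc)\neq0$. Then $A[1/bc]=R[1/bc][b^{\pm1}]$, so $\xi$, and any tangent vector at $\xi$, extends to $A$. By scaling $\xi(b)$ we can make $\xi(B)$ and $\xi(C)$ topologically nilpotent. The image of $A$ is then a local ring that is finite over $\Z_p$. We obtain an irreducible representation $V$ and a self-extension of it. Both have lattices with finite-flat quotients, so both are crystalline at $p$.

By Skinner--Wiles, $V$ comes from a newform of weight $2$ and trivial character. By local-global compatibility its level divides $N$, so it does not have complex multiplication. At a prime $\ell$ dividing its level we have $U_\ell\neq0$, and $U_\ell\Phi_\ell=-\ep_\ell U_\ell$ shows that the $W_\ell$-eigenvalue is $\ep_\ell$. At the other primes it has a stabilization with sign $\ep_\ell$. Thus $\xi$ factors through $\bT$. By Newton--Thorne the self-extension splits. Since traces generate $R$, the tangent vector is zero.
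\end{proof}

\subsection{A complex of Pfaffians}
Up to sign, the five elements \eqref{eq: five} are the $4\times4$ Pfaffians of
\[
\begin{pmatrix}0&v&-s&w&t\\-v&0&0&x&b\\s&0&0&c&-x\\-w&-x&-c&0&0\\-t&-b&x&0&0\end{pmatrix}.
\]
Let $\cP^\ell$ be the Buchsbaum--Eisenbud complex $\tilde S\to\tilde S^5\to\tilde S^5\to\tilde S$ of this matrix, in homological degrees $3$ to $0$. Its middle map is the matrix, and its outer maps are given by the signed Pfaffians. It is a graded-commutative differential graded algebra, and multiplication into degree $3$ is a perfect pairing; see \cite[\S4]{BE} or \cite[Ex.\ 2.1.3]{avramov}. These structures are given by universal formulas, which preserve weights. We will not need exactness.

The basis vectors in degrees $0$ and $3$ have weight $0$. In each of degrees $1$ and $2$ they have weights $1,0,0,0,-1$. Let $\pi_\ell$ be the one of degree $1$ and weight $1$, so that
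\[
\partial\pi_\ell=s_\ell b_\ell-v_\ell x_\ell.
\]
Put $\tilde\cP=\bigotimes_\ell\cP^\ell$ and $\cP=\tilde\cP\otimes_{\tilde S}S$. Write $\cP_{i,j}$ for the part of degree $i$ and weight $j$, and use a bar for reduction modulo $p$. By Lemma \ref{lem: local}, $H_0(\cP)=A$, so $H_*(\cP)$ is an $A$-module. A basis vector of $\cP$ of degree $i$ and weight $e$ satisfies:
\begin{enumerate}[label=(P\arabic*)]
\item $e\leq r$, $i\leq3r$, and $i\leq3r+e$;
\item $i-2e\geq-r$, with equality only for $\prod_\ell\pi_\ell$;
\item $e\leq i$, with equality only for products of some of the $\pi_\ell$.
\end{enumerate}

By Lemma \ref{lem: local}, we can choose $\tilde\sigma\in\tilde\cP_{1,1}$ with $\partial\tilde\sigma=\Omega$. By Proposition \ref{prop: presentation}, its image $\sigma\in\cP_{1,1}$ is a cycle. Note that $\sigma^2=0$.

\begin{lem}\label{lem: sigma}
For $\ell\in\cL$, the coefficient of $\pi_\ell$ in $\sigma$ is a unit. The images of the $\partial\Omega/\partial u_\ell$ for $\ell\mid N$ generate $S_1$ over $S_0$.
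\end{lem}

\begin{proof}
Set all variables of $\tilde S$ to zero except $b=b_\ell$ and $u=u_\ell$. Then $\Omega$ becomes a unit multiple of
\[
(Z_\ell)_{12}=\big((\ell+u)^2/\ell-\ell\big)b=(2+u/\ell)\,ub.
\]
The only Pfaffian that survives is $\partial\pi_\ell$, and it becomes $ub$ if $\ep_\ell=-1$. This proves the first claim.

The $\mu_{\ell',ij}$ do not involve $u_\ell$, and they lie in $\n$ unless $(i,j)=(1,2)$. The entries of $\partial Z_\ell/\partial u_\ell$ lie in $(x_\ell,b_\ell,c_\ell)$. So the displayed formula shows that $\partial\Omega/\partial u_\ell$ maps to a unit multiple of $b_\ell$ modulo $\m S_1$.
\end{proof}

\subsection{A depth estimate}

\begin{lem}\label{lem: depth}
If $i>j\geq1$, then $H_i(\bar\cP)_j=0$. In particular, $H_1(\cP)_1$ is a finite free $\Z_p$-module.
\end{lem}

\begin{proof}
The radical of $\m\bar S$ is $\n_+\cap\n_-$, where $\n_+=(x_\ell,b_\ell)_\ell$ and $\n_-=(x_\ell,c_\ell)_\ell$. The local cohomology of $\bar S$ with support in $\n_+$ lies in degree $2r$ and has weights at most $-r$. For $\n_-$ it lies in degree $2r$ and has weights at least $r$. For $\n=\n_++\n_-$ it lies in degree $3r$. The Mayer--Vietoris sequence now shows that the $\bar S_0$-module $\bar S_k$ has depth at least $2r$ for every $k$, and at least $3r-1$ if $|k|<r$.

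A basis vector of degree $i$ and weight $e$ contributes a summand $\bar S_{j-e}$ to $\bar\cP_{i,j}$. By (P1), $j-e>-r$. If $j-e<r$, this summand has depth at least $3r-1\geq i-j$. If $j-e\geq r$, then $i-j\leq3r+e-j\leq2r$. In both cases its depth is at least $i-j$.

The homology of $\bar\cP_{\bullet,j}$ is finitely generated over $R/pR$, so it has finite length by Proposition \ref{prop: generic}. The acyclicity lemma \cite[Lemme 1.8]{PS} says that a bounded complex of finite modules, with homology of finite length and with $i$th term of depth at least $i$, is exact in positive degrees. Shifting degrees by $j$ gives the first claim. The $p$-torsion of $H_1(\cP)_1$ is a quotient of $H_2(\bar\cP)_1=0$, which gives the second.
\end{proof}

\subsection{Multiplication by $\sigma$}
Give $\bar\cP_{i,j}$ the \emph{total degree} $i-2j$. The operator $\nabla=\partial+\sigma$ lowers total degree by $1$, and $\nabla^2=0$. Write $H^\nabla_k$ for its homology in total degree $k$.

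\begin{lem}\label{lem: total}
We have $H_0^\nabla(\bar\cP)=0$.
\end{lem}

\begin{proof}
On $\tilde\cP$ we have $(\partial+\tilde\sigma)^2=\Omega$. Differentiate this matrix identity with respect to $u_\ell$ and specialize to $\bar S$. The result says that $\partial\Omega/\partial u_\ell$ acts on $(\bar\cP,\nabla)$ by a map that is $\bar S$-linearly null-homotopic. By Lemma \ref{lem: sigma}, the same holds for every $b_\ell$.

Number the $b_\ell$ as $b_1,\dots,b_r$ and put $\cP^{[k]}=\bar\cP/(b_1,\dots,b_k)\bar\cP$. The homotopies descend to these quotients. In the exact sequence
\[
0\to\cP^{[k]}\xrightarrow{b_{k+1}}\cP^{[k]}\to\cP^{[k+1]}\to0,
\]
the first map has total degree $-2$ and is zero on homology. So the connecting map $H^\nabla_{-k-1}(\cP^{[k+1]})\to H^\nabla_{-k}(\cP^{[k]})$ is surjective. It therefore suffices to prove that $H^\nabla_{-r}(\cP^{[r]})=0$.

The ring $\bar S/(b_1,\dots,b_r)$ has no positive weights. By (P2), the part of $\cP^{[r]}$ of total degree $-r$ is generated over $\bar S_0$ by $\prod_\ell\pi_\ell$. In $\cP^{[r]}$ we have $\partial\pi_\ell=0$, and $\sigma$ is a combination of the $\pi_\ell$. Choose $\ell_*\in\cL$. By Lemma \ref{lem: sigma}, $\nabla(\prod_{\ell\neq\ell_*}\pi_\ell)$ is a unit multiple of $\prod_\ell\pi_\ell$, as required.
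\end{proof}

\begin{prop}\label{prop: injective}
Multiplication by $\sigma$ is an injection $R/pR\to H_1(\bar\cP)_1$.
\end{prop}

\begin{proof}
Let $a_0\in\bar S_0$ represent an element of the kernel, so that $\sigma a_0+\partial a_1=0$ for some $a_1\in\bar\cP_{2,1}$. Suppose that $j\geq1$ and that $a_j\in\bar\cP_{2j,j}$ satisfies $\sigma a_{j-1}+\partial a_j=0$. Then $\sigma a_j\in\bar\cP_{2j+1,j+1}$ is a $\partial$-cycle, because $\sigma^2=0$. By Lemma \ref{lem: depth}, it equals $-\partial a_{j+1}$ for some $a_{j+1}\in\bar\cP_{2j+2,j+1}$.

The sum $\sum_ja_j$ is finite, and it is a $\nabla$-cycle of total degree $0$. By Lemma \ref{lem: total}, it is a $\nabla$-boundary. Comparing components in homological degree $0$ gives $a_0\in\partial\bar\cP_{1,0}$. Thus $a_0$ is zero in $R/pR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: R=T} for $p\nmid N$]
Choose a surjection $\Z_p^k\to R$ that is bijective modulo $p$. Its composite with $\sigma:R\to H_1(\cP)_1$ is a map of finite free $\Z_p$-modules by Lemma \ref{lem: depth}, and it is injective modulo $p$ by Proposition \ref{prop: injective}. So the composite is split injective. Hence $R$ is $\Z_p$-free, and Proposition \ref{prop: generic} gives $R\cong\bT$.
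\end{proof}

\section{The Gorenstein defect}\label{sec: defect}

We have just seen that $\sigma:R\to H_1(\cP)_1$ is split injective over $\Z_p$. In this section we dualize this map to find generators of $R^\vee$. Assume that $\#\cL\geq2$. If $n=0$, then $\bT=\Z_p$ by \eqref{eq: Ohta}, so assume also that $n\geq1$. Put $Q=\bT^0[1/p]$. Then $R[1/p]=\Q_p\times Q$, and $BC$ generates the unit ideal of $Q$.

\subsection{Duality}
Let $X=\operatorname{Proj}S_{\geq0}$. This scheme is projective over $S_0$. It is obtained from the total space of $\cO^r\oplus\cO(-1)^r$ on $\mathbb P^{r-1}_{\Z_p}$ by completing the ring of global functions. So it is regular of dimension $3r$, and its canonical sheaf is trivial. Write $\bH^i(j)$ for the hypercohomology of $\cP(j)$ on $X$, with $\cP_i$ placed in cohomological degree $-i$. These groups are finite $R$-modules.

Let $\cH$ be the $r$th local cohomology module of $S$ with support in $(b_\ell)_\ell$. Its weights are at most $-r$, and $\cH_{-r}$ is generated by the class $\eta$ of $1/\prod_\ell b_\ell$. The element $\eta$ is killed by $S_{>0}$. The \v Cech complex gives exact triangles
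\begin{equation}\label{eq: triangle}
\cP_{\bullet,j}\to R\Gamma(X,\cP(j))\to(\cP\otimes_S\cH)_{\bullet,j}[1-r],
\end{equation}
compatible with $\sigma$. The third term is zero for $j\geq1$, by (P1). For every $j$, its homology is $BC$-power torsion, so $\bH^0(j)\otimes_RQ=A_j\otimes_RQ$. This is a free $Q$-module of rank one.

\begin{lem}\label{lem: duality}
There is a surjection of $R$-modules $\Pi:\bH^0(-1)\to R^\vee$ that kills $\sigma\bH^1(-2)$. It induces an isomorphism $C\otimes_RQ\cong R^\vee\otimes_RQ$.
\end{lem}

\begin{proof}
Multiplication in $\cP$ gives $\Hom_S(\cP,S)[3r]\cong\cP$, and $\sigma$ is self-adjoint up to sign. The normalized dualizing complex of $X$ is $\cO_X[3r]$. On complexes of $S_0$-modules whose cohomology is finite over $\Z_p$, local duality identifies the dualizing functor with $R\!\Hom_{\Z_p}(-,\Z_p)[1]$. Grothendieck duality therefore gives
\[
R\Gamma(X,\cP(-j))\cong R\!\Hom_{\Z_p}(R\Gamma(X,\cP(j)),\Z_p)[1],
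\]
compatibly with $\sigma$ up to sign. For $j=1$ we get a surjection $\bH^0(-1)\to(H_1(\cP)_1)^\vee$. Let $\Pi$ be its composite with the dual of the split injection $\sigma:R\to H_1(\cP)_1$. It kills $\sigma\bH^1(-2)$ because $\sigma^2=0$. Finally, a surjection between free $Q$-modules of rank one is an isomorphism.
\end{proof}

Let $C'\subset R^\vee$ be the image of $C$ under $\Pi$. Since $C/IC$ is finite, $C'$ lies in the summand $R^\vee\otimes_RQ$ of $R^\vee[1/p]$. By Lemma \ref{lem: duality}, it is a faithful $\bT^0$-module.

\begin{lem}\label{lem: C}
The $n$ elements $c_\ell$ with $\ell\equiv-\ep_\ell\pmod p$ form a basis of $C'/\m C'$. The other $c_\ell$ lie in $\m C'$.
\end{lem}

\begin{proof}
By \eqref{eq: torsion}, the $c_\ell$ define a surjection $\bigoplus_\ell\Z_p/(1+\ep_\ell\ell)\to C'/IC'$. A faithful module has zero Fitting ideal, so $\#(C'/IC')\geq\#(\bT^0/I\bT^0)$. By \eqref{eq: Ohta}, the surjection is bijective.
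\end{proof}

\subsection{The remaining generator}
Consider the exterior algebra over $S$ on symbols $e_\ell$, with the derivation $\iota$ defined by $\iota(e_\ell)=b_\ell$. Let $e_N$ be the product of all the $e_\ell$. Choose $V_\ell\in\bigoplus_{\ell'}S_0e_{\ell'}$ with $\iota(V_\ell)=v_\ell$, and put
\[
M_\ell=s_\ell e_\ell-x_\ell V_\ell,\qquad\text{so that}\quad\iota(M_\ell)=\partial\pi_\ell.
\]
Modulo $\m$, the vector $M_\ell$ is zero if $\ell\in\cL$, and is a unit multiple of $e_\ell$ otherwise. Fix $\ell_*\in\cL$.

\begin{lem}\label{lem: f}
There is $f\in\bH^0(-1)$ such that $R^\vee=C'+R\,\Pi(f)$ and, over $A\otimes_RQ$,
\begin{equation}\label{eq: f}
\iota(fe_N)=\pm\bigwedge_{\ell\neq\ell_*}M_\ell.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq: triangle}, the quotient of $\bH^0(-1)$ by $\sigma\bH^1(-2)$ and the image of $C$ is
\[
H_{r-1}(\cP\otimes\cH)_{-1}\big/\sigma H_{r-2}(\cP\otimes\cH)_{-2}.
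\]
By (P3), the module $(\cP\otimes\cH)_{i,i-r}$ is spanned by the products of $\eta$ with $i$ of the $\pi_\ell$. It consists of cycles, since $(\cP\otimes\cH)_{i-1,i-r}=0$. On these modules $\sigma$ acts as a combination of the $\pi_\ell$ in which $\pi_{\ell_*}$ has a unit coefficient. Hence the quotient above is generated by $\eta\prod_{\ell\neq\ell_*}\pi_\ell$. We must lift this class to an element $f$ satisfying \eqref{eq: f}.

The $\pi_\ell$ with $\ell\neq\ell_*$ generate a subcomplex of $\cP$, namely the Koszul complex of the $r-1$ linear forms $\iota(M_\ell)$. It is pulled back from the universal case, in which the entries of the $M_\ell$ are indeterminates and the base is $\mathbb P^{r-1}_{\Z[M]}$. There the forms cut out a vector bundle $Y$ over $\mathbb P^{r-1}_\Z$, and the Koszul complex resolves $\cO_Y$. It follows that $H^0(Y,\cO)=\Z[M]$, and that $H^0(Y,\cO(-1))$ is free of rank one, generated by the lift $f$ of $\eta\prod_{\ell\neq\ell_*}\pi_\ell$.

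Let $\Delta_\ell$ be the signed maximal minors of $M$. By Cramer's rule, the fractions $\Delta_\ell/b_\ell$ glue to a section of $\cO_Y(-1)$, which is $af$ for some $a\in\Z[M]$. Since $b_\ell f\in\Z[M]$, the element $a$ divides every $\Delta_\ell$. So $a=\pm1$, which is \eqref{eq: f}. Now pull $f$ back to $X$.
\end{proof}

\begin{lem}\label{lem: action}
We have $BC\cdot\Pi(f)\subset\m C'$. For $\ell\neq\ell_*$ we have $x_\ell\Pi(f)=\delta_\ell c_\ell$ with $\delta_\ell\in R$. If $\cL\neq\{\ell,\ell_*\}$, then $\delta_\ell\in\m$. If $\cL=\{\ell,\ell_*\}$ and $\ell\equiv1\pmod p$, then $\delta_\ell$ is a unit exactly when $\ell_*$ is not a $p$th power modulo $\ell$.
\end{lem}

\begin{proof}
Both $IR^\vee$ and $C'$ lie in the summand $R^\vee\otimes_RQ$, so we may compute in $A\otimes_RQ$. Since $\#\cL\geq2$, the right side of \eqref{eq: f} has coefficients in $\m$. Thus each $b_\ell f$ lies in the image of $\m$, which gives the first claim.

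The first and last equations of \eqref{eq: five} give
\[
x_\ell M_\ell=c_\ell(b_\ell V_\ell-v_\ell e_\ell)=c_\ell\,\iota(e_\ell\wedge V_\ell).
\]
Over $A\otimes_RQ$, the derivation $\iota$ kills every $M_{\ell'}$ and is injective in top degree. Multiplying \eqref{eq: f} by $x_\ell$, we find $x_\ell f=\delta_\ell c_\ell$, where
\[
\delta_\ell\,e_N=\pm\,e_\ell\wedge V_\ell\wedge\bigwedge_{\ell'\neq\ell,\ell_*}M_{\ell'}.
\]
This is zero modulo $\m$ unless $\cL=\{\ell,\ell_*\}$. In that case, $\delta_\ell$ is congruent to a unit times the coefficient of $b_{\ell_*}$ in $v_\ell$. Evaluate $v_\ell$ on the tangent vector given by the Kummer class of $\ell_*$. This shows that the coefficient is, up to a unit, the value of the Kummer cocycle at $\Fr_\ell$. For $\ell\equiv1\pmod p$, this value vanishes exactly when $\ell_*$ is a $p$th power modulo $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: defect} for $p\nmid N$]
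For each $\ell$ we can choose $\ell_*\in\cL$ different from $\ell$. Lemmas \ref{lem: C}, \ref{lem: f}, and \ref{lem: action} therefore show that $IR^\vee\subset C'$, and that the image of $IR^\vee$ in $C'/\m C'$ has dimension $n'$. The module $R^\vee/C'$ is cyclic, infinite, and killed by $I$, so it is isomorphic to $\Z_p$. Consequently
\[
\dim_{\F_p}R^\vee/\m R^\vee=1+\dim_{\F_p}C'/(\m C'+IR^\vee)=1+n-n'.
\]
It also follows that $C'$ is saturated in $R^\vee$. So $C'=(\bT^0)^\vee$, and Lemma \ref{lem: C} gives $\df(\bT^0)=n-1$.
\end{proof}

\section{Levels divisible by $p$}\label{sec: p divides N}

Suppose now that $p\mid N$. We complete the proofs of Theorems \ref{thm: R=T} and \ref{thm: defect}.

\subsection{The case $\ep_p=1$}
Here the condition at $p$ defining $R$ is again finite-flatness, so $R$ is the ring of level $N/p$. Restriction to $p$-old forms gives maps $R\to\bT\to\bT_{N/p}$ whose composite is an isomorphism. The first map is surjective, so both are isomorphisms. The set $\cL$ and the numbers $n$ and $n'$ are the same at both levels.

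\subsection{The case $\ep_p=-1$}
Here the condition at $p$ is ordinarity: $\rho|_{G_p}$ is an extension of an unramified character $\psi$ lifting $1$ by $\kappa\psi^{-1}$. The space $L_p$ now contains all of $H^1(\Q_p,\F_p(1))$. So the global tangent space gains the Kummer class of $p$, and $A^\all$ needs one further generator $b_p$, of weight $1$.

There is no further relation. Indeed, in the proof of Proposition \ref{prop: presentation} the character $\psi$ always lifts to $A'$. So the obstruction to an ordinary lift at $p$ lies in $H^2(\Q_p,\F_p(1))$, and it equals $o(\phi)|_p$. If $\phi(Z_\ell-1)=0$ for all $\ell\neq p$, this obstruction vanishes by reciprocity, and the argument concludes as before.

Adjoin two more variables $x_p$ and $c_p$ that map to zero in $A$, so that $S$ has its previous form. Let $\cP^p$ be the Koszul algebra on the sequence $(x_p,c_p,0)$. Call its third generator $\pi_p$, give it weight $1$, and put $\sigma=\pi_p$. Then $H_0(\cP)=A$, the algebra $\cP$ is self-dual, and (P1)--(P3) hold.

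Proposition \ref{prop: generic} holds with the same proof. The representations that occur are now ordinary, hence semistable at $p$, and a form that is new at $p$ has $a_p=\psi(\Fr_p)=1$, hence $W_p$-eigenvalue $-1$. So Lemma \ref{lem: depth} holds too. Proposition \ref{prop: injective} is immediate, because the exterior algebra on $\sigma$ is a tensor factor of the complex $\cP$. This proves Theorem \ref{thm: R=T}. Section \ref{sec: defect} applies with $\ell_*=p$, and no other choice of $\ell_*$ is needed because $x_p=0$ in $R$. This proves Theorem \ref{thm: defect}.

\section{Ranks at level $\ell_0\ell_1$}\label{sec: ranks}

In this section we make the presentation explicit for two primes and interpret it in terms of number fields. Parts (1) and (2) of Assumption \ref{assump} are in force. Part (3) is assumed only in \S\S\ref{subsec: tower}--\ref{subsec: comparison}. There are no Eisenstein-congruent cusp forms of level $\ell_1$ \cite{mazur}, so the number of newforms of level $N$ contributing to $\bT$ is
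\[
d=\rk\bT-\rk\bT_{\ell_0}.
\]

\subsection{Equations modulo $p$}
Put $\tau=\tr\Phi_{\ell_1}-\ell_1-1$ and $b_1=b_{\ell_1}$. Diagonalize $\Phi_{\ell_1}$ over $\bar S$ by a change of basis that respects weights and is trivial modulo $\n$. Let $x',b',c'$ be the entries of $U_{\ell_1}$ in the new basis. The trace-zero part of $\Sigma_{\ell_1}^{\ell_1}$ is a multiple of $U_{\ell_1}$ by a scalar congruent to $\ell_1$. Since $\ell_1\not\equiv\pm1\pmod p$, it follows that $Z_{\ell_1}=1$ is equivalent to
\[
x'=c'=\tau b'=0.
\]
These equations imply \eqref{eq: US} at $\ell_1$. Over $S'=\bar S/(x',c')$, the matrix $Z_{\ell_1}-1$ is a unit multiple of $\tau U_{\ell_1}$, and the entries of $U_{\ell_1}$ are multiples of $b_1$. The relation $\Omega=0$ thus puts $\tau b_1$ in the ideal generated by the entries of $Z_{\ell_0}-1$.

From now on, symbols without a subscript refer to $\ell_0$. Let $\Phi^0$ be the trace-zero part of $\Phi$. Since $\det\Phi=1$ modulo $p$, we have $\Phi=\sqrt{1+(\Phi^0)^2}+\Phi^0$, so $\Phi-1$ is an invertible matrix times $\Phi^0$. We have shown that
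\[
S'=\F_p\{x,b,c,b_1\},\qquad A^\all/p=S'/(Z-1),\qquad A/p=S'/(\theta,\Phi^0U).
\]
Put $y=b_1c$ and $z=bc$. Then $S'_0=\F_p[\![x,y,z]\!]$ and $S'_{-1}=S'_0c$. Write $w=\lambda c$ and
\[
\Phi^0-\lambda U=\begin{pmatrix}g&h\\0&-g\end{pmatrix},\qquad h=h_0b+h_1b_1,
\]
with $\lambda,g,h_0,h_1\in S'_0$. The ideal defining $A/p$ is $(\theta,gx,hc,gc,gb-hx)$. Taking weight zero parts, and recalling that $\theta=x^2+z$, we get
\begin{equation}\label{eq: R mod p}
R/pR=\F_p[\![x,y,z]\!]/(\theta,hc,gx,gy),\qquad\bT_{\ell_0}/p\bT_{\ell_0}=R/(p,y).
\end{equation}
The second formula holds because $b_1=0$ is the condition of being unramified at $\ell_1$.

If $q$ is a power of $p$, then
\begin{equation}\label{eq: Sigma power}
\Sigma^q=\sqrt{1+\theta^q}+\theta^{(q-1)/2}U.
\end{equation}
Hence $Z-1\equiv[\Phi^0,U]\Phi^{-1}\Sigma^{-1}\pmod{\theta^2}$. The entries of $[\Phi^0,U]$ are $\pm hc$, $2(gb-hx)$, and $-2gc$. So the relation $\Omega=0$ takes the form
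\begin{equation}\label{eq: syzygy}
\nu_0\tau b_1\equiv gb-hx+\nu_1hc+\nu_2gc\pmod{\theta^2},
\end{equation}
where $\nu_i\in S'_i$ and $\nu_0$ is a unit.

\begin{lem}\label{lem: linear terms}
We have $h_1\in\m$. The constant term of $h_0$ equals the coefficient of $x$ in $g$, and it is non-zero if and only if $\rk\bT_{\ell_0}=2$.
\end{lem}

\begin{proof}
Up to a unit, the constant term of $h_1$ is the value at $\Fr_{\ell_0}$ of the Kummer cocycle of $\ell_1$, which is zero. The stated equality follows by comparing coefficients of $xb$ in \eqref{eq: syzygy}. Finally, \eqref{eq: R mod p} gives $\bT_{\ell_0}/p\bT_{\ell_0}=\F_p[\![x]\!]/(h_0x^2,gx)$, where $y=0$ and $z=-x^2$.
\end{proof}

\subsection{The tower of fields}\label{subsec: tower}
Assume that $\rk\bT_{\ell_0}=2$. By Lemma \ref{lem: linear terms}, the elements $g$, $hc$, and $y$ are coordinates on $S'_0$. Let
\[
\Theta\in S'_0/(g,hc)=\F_p[\![y]\!]
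\]
be the image of $\theta$. This power series controls the rank.

\begin{proof}[Proof of Theorem \ref{thm: ranks}(2)]
In $S'_0/(hc)=\F_p[\![g,y]\!]$ we have $z=-h_1y/h_0$. So $x$ and $y$ generate the maximal ideal, and $\theta$ lies in its square. By \eqref{eq: R mod p},
\[
R/pR=\F_p[\![g,y]\!]/(g^2,gy,\Theta),\qquad\ord_y\Theta\geq2.
\]
Theorem \ref{thm: R=T} now gives
\begin{equation}\label{eq: order}
\ord_y\Theta=d+1.
\end{equation}
The socle of $R/pR$ has basis $g,y^d$, so $\bT$ is not Gorenstein.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: ranks}(3)]
Let $\rho_k$ be admissible. After conjugation, it is given by a map $S'\to\Lambda_k$ that kills $Z-1$, sends $b_1$ to $1$, and sends $x,b,c$ into $(y)$. All lower-left entries of $\rho_k$ are multiples of $c$, and a stable line must be an eigenline of $\cc$. So condition (c) of Definition \ref{defn: admissible} says that $c$ generates $(y)$. Applying an automorphism of $\Lambda_k$, we may assume that $c=y$.

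Condition (b) says that $\Phi^0=\lambda'U$ for some $\lambda'\in\Lambda_k$. The lower-left entries give $(\lambda'-\lambda)y=0$, and so $\lambda'U=\lambda U$. Thus (b) is equivalent to $g=h=0$. By Lemma \ref{lem: linear terms}, after setting $b_1=1$ we have
\[
\F_p[\![x,b,c]\!]/(g,h)=\F_p[\![y]\!],\qquad c=y,
\]
and $\theta$ maps to $\Theta$. This proves uniqueness.

Conversely, the resulting map $S'\to\F_p[\![y]\!]\to\Lambda_k$ defines an admissible representation whenever it kills $Z-1$. Over $\F_p[\![y]\!]$ the matrices $\Phi$ and $\Sigma$ commute, so $Z=\Sigma^{1-\ell_0}$. Let $q$ be the $p$-part of $\ell_0-1$. By \eqref{eq: Sigma power} and \eqref{eq: order}, $\rho_k$ exists exactly when
\[
k\leq1+(d+1)(q-1)/2.
\]
This range includes all $k\leq d+1$.

Let $\Gamma_k\subset\mathrm{SL}_2(\Lambda_k)$ be the $p$-group of matrices that are upper unipotent modulo $y$. For $k\geq2$, its Frattini quotient is $\F_p^2$, through the upper-right entry and the lower-left entry divided by $y$, both taken modulo $y$. The elements $\gamma_{\ell_1}$ and $\gamma_{\ell_0}$ map to $(1,*)$ and $(0,1)$. So the image of $G_{\Q(\zeta_p)}$ is all of $\Gamma_k$, as is also clear for $k=1$. This group acts transitively on the $p^{2k-1}$ vectors whose second coordinate is $1$ modulo $y$. Every vector allowed in Definition \ref{defn: admissible} is a scalar multiple of one of these. The claims about $K_k$ follow.
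\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: ranks}(4)]
By \eqref{eq: order}, the inequality in the statement is equivalent to $\ord_y\Theta\geq k+1$. We compute over $\F_p[\![y]\!]$, where $U$ is divisible by $y$.

Suppose that $\ord_y\Theta\geq k+1$. Then $\rho_k$ exists. The vector $e=(x/y,1)^T$ satisfies $Ue=(\Theta/y,0)^T$, which is zero modulo $y^k$. Modulo $y^k$ we also have $\Sigma=1+U$ and $\Phi=1+\lambda U$. So $G_{\ell_0}$ fixes $e$. Since $\zeta_p\in\Q_{\ell_0}$, the field $K_k$ embeds in $\Q_{\ell_0}$.

Conversely, suppose that $K_k$ embeds in $\Q_{\ell_0}$. Then $\Sigma$ fixes a vector of $\Lambda_k^2$ that is non-zero modulo $y$. The matrix $(\Sigma-1)/y$ kills this vector modulo $y^{k-1}$, so its determinant is divisible by $y^{k-1}$. Since $\det(\Sigma-1)=2-2\sqrt{1+\Theta}$ is a unit multiple of $\Theta$, we get $\ord_y\Theta\geq k+1$.
\end{proof}

\subsection{The conditions (i) and (ii)}\label{subsec: comparison}
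We recall the cochains of \cite[\S2]{part2}. The cocycle $c\up1$ has values in $\F_p(-1)$, is ramified only at $\ell_0$, and vanishes on $G_{\ell_1}$. The cochain $a\up1$ has coboundary $-b\up1\smile c\up1$, and $d\up1=b\up1c\up1-a\up1$. The restriction of $a\up1$ to $G_K$ cuts out $K'$. Condition (i) is equivalent to $a\up1|_{G_{\ell_1}}=0$ \cite[\S4.5]{part2}.

\begin{proof}[Proof of Theorem \ref{thm: ranks}(1)]
We compute the local invariants of the $2$-cocycle
\[
a\up1\smile b\up1+b\up1\smile d\up1\in Z^2(G,\F_p(1)).
\]
At $\ell_0$ it vanishes, because $b\up1$ does.

For $\xi\in\F_p(-1)$, the cocycle is unchanged on replacing $a\up1$ and $d\up1$ by $a'=a\up1+b\up1\smile\xi$ and $d'=d\up1-\xi\smile b\up1$. The normalization of $a\up1$ at $p$ says that, for a suitable $\xi$, the restrictions of $a'$ and $-d'$ to $G_p$ are the same unramified homomorphism \cite[\S\S2.3, 2.6]{part2}. The class at $p$ is therefore $2a'\cup b\up1$. It vanishes because $\ell_1$ is a unit at $p$.

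On $G_{\ell_1}$, the cochain $a\up1=-d\up1$ is a homomorphism, and it is unramified because $\ell_1\not\equiv1\pmod p$. The class at $\ell_1$ is $2a\up1\cup b\up1$, whose invariant is a unit multiple of $a\up1(\Fr_{\ell_1})$. By reciprocity this is zero.
\end{proof}

It follows that the cochain $b\up2$ of \cite[\S2.4]{part2}, which cuts out $K''/K$, always exists. The representation
\[
\begin{pmatrix}\omega(1+ya\up1)&b\up1+yb\up2\\y\omega c\up1&1+yd\up1\end{pmatrix}:G\to\GL_2(\Lambda_2)
\]
is finite-flat at $p$ by \cite[\S2.6]{part2}. On $G_{\ell_0}$ it equals $1+yc\up1\sm\alpha\beta1{-\alpha}$, where $\alpha$ and $\beta$ are the invariants of that paper. So it is admissible, and the vector $(0,1)^T$ gives $K_2\cong K'K''$. We also see that the invariant $\alpha^2+\beta$ of \cite{part1,part2} is a unit multiple of the coefficient of $y^2$ in $\Theta$.

\subsection{When Merel's number vanishes}

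\begin{proof}[Proof of Theorem \ref{thm: non-Merel}]
By Lemma \ref{lem: linear terms}, modulo $\n^3$ we can write
\[
g\equiv g_1x^2+g_2y+g_3z,\qquad h\equiv x(h'b+h''b_1),
\]
with coefficients in $\F_p$. Compare terms of degree at most $3$ in \eqref{eq: syzygy}, using $yb=zb_1$. This gives $g_1=h'$, $g_3=0$, and
\[
\nu_0\tau\equiv g_2z-h''x^2\pmod{\n^3}.
\]
Let $\chi$ be a character of conductor $\ell_0$ and order $p$, with values in $\F_p[x]/(x^3)$, that is non-trivial modulo $x^2$. Then $\omega\chi\oplus\chi^{-1}$ is a point of $A^\all$ at which $z=0$. At this point $\tau=0$, because $\chi(\ell_1)=1$. Hence $h''=0$. It follows that the image of $T_{\ell_1}-\ell_1-1$ in $\bT_{\ell_0}/(p,\mathfrak I^3)=\F_p[x]/(x^3)$ is a unit multiple of $g_2x^2$. We must show that $d=1$ exactly when $g_2\neq0$.

Work in $S'_0/(\theta)=\F_p[\![x,y]\!]$. Multiply \eqref{eq: syzygy} by $c$ and set $y=0$. Then $\nu_1c\in(x^2)$ and $\nu_2c^2\in(x^4)$, so $hc\equiv-\nu xg\pmod y$ for some $\nu\in1+x\F_p[\![x]\!]$. Write $hc+\nu xg=yF$. The coefficients found above give
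\[
F\equiv g_2x\pmod{(x^2,y)},\qquad g\equiv g_2y\pmod{(x,y)^2}.
\]
By \eqref{eq: R mod p}, $R/pR=\F_p[\![x,y]\!]/(yF,xg,yg)$. This ring is finite, so $g,yF$ is a regular sequence. Writing $\operatorname{col}$ for the colength of an ideal of $\F_p[\![x,y]\!]$, we obtain
\[
\rk\bT=1+\operatorname{col}(g,yF)=1+\operatorname{col}(g,y)+\operatorname{col}(g,F).
\]
Likewise $\rk\bT_{\ell_0}=1+\operatorname{col}(g,y)$. Thus $d=\operatorname{col}(g,F)$. This equals $1$ exactly when the linear terms of $g$ and $F$ are independent, that is, when $g_2\neq0$.
\end{proof}

\end{document}
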